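\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tht}{\vartheta}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bx}{\mathbf x}
\newcommand{\bb}{\mathbf b}
\newcommand{\bA}{\mathbf A}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{df}{Definition}

\title[Divergent differentially algebraic series]
{Asymptotics of divergent differentially algebraic series and the transcendence of graph histories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
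We determine the asymptotic form of the coefficients of every divergent power series that satisfies an algebraic differential equation. The coefficients have a complete, non-vanishing expansion in terms $n!^s\omega^{-n}e^{Q(n)}n^\beta(\log n)^k$, where $s$ is rational and $Q$ is a polynomial in a root of $n$. Up to finitely many constants, the expansion is dictated by the linearized equation. Nothing is assumed about the order, the rank or the resonances of the equation. For recursive specifications with pointing we deduce a universal asymptotic law.

The result also proves transcendence. No algebraic differential equation holds for the ordinary generating functions of histories of growing graphs and hypergraphs, of closed lambda-terms, or of labelled trees. Finally, if an ordinary generating function is differentially algebraic and its Borel transform is meromorphic, then the transform has finitely many poles and finite order. This proves the Pak--Yeliussizov conjecture for large classes of sequences.
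\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Generating functions with radius of convergence zero arise when a combinatorial construction may refer back to what has been built so far. Maps, chord diagrams and lambda-terms are classical examples. A recent one is provided by the histories of growing graphs of Azzouz, Bodini, Durand and Gittenberger~\cite{ABDG}. With two methods tailored to their two models, these authors obtained asymptotic formulas involving the Lambert $W$-function, of rough size $(n/\log n)^{2n}$. They recall Klazar's theorem~\cite{Klazar} that the series of their directed model satisfies no algebraic differential equation, although its Borel transform does. They close with the wider theme of extracting precise asymptotics from divergent series.

For convergent series, analytic combinatorics has universal schemas~\cite{FS}. For divergent series given by a \emph{linear} differential equation, the possible asymptotic forms are known from the theory going back to Birkhoff and Trjitzinsky~\cite{BT}, see also~\cite{Ramis,Immink}. For \emph{nonlinear} equations, Maillet~\cite{Maillet} proved a bound $|a_n|\le C^{n+1}n!^s$. Malgrange~\cite{Malgrange} read off an admissible $s$ from the linearized equation, and Sibuya~\cite[App.~2]{Sibuya} showed that the optimal $s$ belongs to a finite set of rationals. Formal solutions are multisummable~\cite{Braaksma}, and \'Ecalle's theory of resurgence~\cite{Ecalle} leads one to expect that the linearization governs the coefficients. This has been worked out for non-resonant systems of rank one~\cite{Costin} and for particular equations such as Painlev\'e~I~\cite{GIKM}. In combinatorics, the methods of Bender~\cite{Bender} and Borinsky~\cite{Borinsky} carry a known expansion through algebraic operations, while nonlinear differential equations have been treated family by family, see for instance~\cite{BGGJ,Bodini}. We know of no earlier result that gives the asymptotic form of the coefficients for all equations.

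Klazar's theorem belongs to a second line of work. Pak and Yeliussizov conjectured that if the ordinary and the exponential generating function of a sequence are both differentially algebraic, then both are D-finite, see~\cite{Pak,BDR}. Klazar's method and the Galois-theoretic method of Bostan, Di~Vizio and Raschel~\cite{BDR} confirm this for sequences whose ordinary generating function satisfies a suitable difference equation. Examples are the Bell, Bernoulli and Euler numbers.

We contribute to both lines. First, we prove that \emph{the coefficients of every divergent differentially algebraic series have an asymptotic expansion of the same kind as in the linear case} (Theorem~\ref{main}). The expansion solves the linearized recurrence formally and never vanishes. For specifications with nonnegative coefficients it reduces to the universal law
\[
a_n\sim C\,n!^s B^n e^{Q(n)}n^\beta ,
\]
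up to periodicity (Theorem~\ref{schema}). The proof works directly on the coefficients and uses no summation theory.

Second, we obtain criteria for differential transcendence that need no functional equation. They show that growth of Lambert type is impossible, which covers histories for every pol\-y\-no\-mi\-al growth rule (Theorem~\ref{histories}). They also apply to Cayley's series $\sum n^{n-1}t^n$ (Theorem~\ref{cayley}). For meromorphic exponential generating functions we reduce the Pak--Yeliussizov conjecture to entire functions of finite order (Theorem~\ref{mero}). That remaining case is not settled here.

\medskip
The plan is the following. Section~\ref{sec:lin} introduces the linearized recurrence and determines the growth rate. Section~\ref{sec:main} proves the asymptotic expansion, and Section~\ref{sec:schema} specializes it to recursive specifications. Section~\ref{sec:hist} treats histories and trees, and Section~\ref{sec:mero} treats meromorphic Borel transforms.

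\subsubsection*{Notations and facts}
We write $\tht=t\,\frac{d}{dt}$ and denote by $\C\{t\}$ the ring of convergent power series. A series $f=\sum_{n\ge0}a_nt^n\in\C[[t]]$ is \emph{differentially algebraic}, or \emph{D-algebraic}, if
\[
P[f]:=P(t,f,\tht f,\dots,\tht^rf)=0
\]
for a nonzero $P\in\C\{t\}[y_0,\dots,y_r]$. The usual definition requires polynomial coefficients. Allowing convergent ones only strengthens our results. By counting transcendence degrees, D-algebraic series form a ring stable under $\tht$, and a power series that solves a nonzero linear differential equation with D-algebraic coefficients is D-algebraic.

Let $\cQ_p$ be the space of functions $\sum_{m=1}^{p-1}q_mn^{m/p}$ with $q_m\in\C$. The main theorem relies on two published results.
\begin{itemize}
\item[(F1)] If $f$ is D-algebraic, then $|a_n|^{1/n}=O(n^S)$ for some $S$~\cite{Maillet,Malgrange}.
\item[(F2)] Let $\bA\in GL_D(\C((n^{-1/p})))$. After replacing $p$ by a multiple, the system $Y(n)=\bA(n)Y(n-1)$ has a formal solution $\hat F(n)\,n^Ge^{\Lambda(n)}$. Here $\hat F\in GL_D(\C((n^{-1/p})))$, the matrix $\Lambda$ is diagonal with entries $\mu_\nu n\log n+n\log\lambda_\nu+Q_\nu(n)$, where $\mu_\nu\in\frac1p\Z$ and $Q_\nu\in\cQ_p$, and $G$ is a constant Jordan matrix commuting with $\Lambda$. See~\cite{Turrittin,Praagman} or~\cite[Ch.~6]{vdPS}.
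\end{itemize}
If $\bA$ is a power series in $n^{-1/p}$ and $\bA(\infty)$ is invertible, then all $\mu_\nu$ vanish and the $\lambda_\nu$ are eigenvalues of $\bA(\infty)$. To see this, compare leading terms in the columns that contain no logarithm.

\section{The linearized recurrence and the growth rate}\label{sec:lin}

Let $f$ be D-algebraic. We always use an equation with $(\partial_{y_r}P)[f]\ne0$. One exists: take $r$ minimal, and then the degree in $y_r$ minimal.

\begin{df}
The \emph{linearization} of the equation at $f$ is
\[
L=\sum_{i=0}^r(\partial_{y_i}P)[f]\,\tht^i=\sum_{j\ge0}t^j\ell_j(\tht).
\]
Let $d_j$ be the degree and $\gamma_j$ the leading coefficient of the polynomial $\ell_j$, with $d_j=-\infty$ and $\gamma_j=0$ if $\ell_j=0$. Note that $\max_jd_j=r$. For $s>0$ set
\[
\sigma(s)=\max_j\,(d_j-sj),\qquad \chi_s(z)=\sum_{j:\ d_j-sj=\sigma(s)}\gamma_jz^j .
\]
We call $s$ \emph{critical} if the polynomial $\chi_s$ is not a monomial.
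\end{df}

The critical values are the break points of the piecewise linear function $\sigma$. They are rational, and there are at most $r$ of them. We first show that no growth rate between two consecutive critical values can occur.

\begin{lemma}\label{gap}
Let $0\le s<S$ and assume that $(s,S)$ contains no critical value. If $|a_n|^{1/n}=o(n^S)$, then $|a_n|^{1/n}=O(n^s)$.
\end{lemma}

\begin{proof}
A single index $h$ maximizes $d_j-xj$ for all $x\in(s,S)$. Letting $x$ tend to the endpoints gives
\begin{equation}\label{polygon}
d_j\le d_h-S(h-j)\quad(j<h),\qquad d_j\le d_h+s(j-h)\quad(j>h).
\end{equation}
Fix $J>h$ that exceeds some index $j$ with $d_j=r$. Then $r\le d_h+s(J-h)$.

Write $f=u+t^Jv$, where $u$ is a polynomial of degree less than $J$ and $v=\sum v_nt^n$. We may assume $v\neq0$. In the Taylor expansion of $P[u+t^Jv]$, the terms that are nonlinear in $v$ carry a factor $t^{2J}$. The linear term equals $\sum_{j<J}t^j\ell_j(\tht)(t^Jv)$, up to terms with the same factor. Hence there is $H\in\C\{t\}[y_0,\dots,y_r]$ such that
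\begin{equation}\label{prepared}
\sum_{j<J}\ell_j(m+J-j)\,v_{m-j}=[t^{m-J}]H[v]\qquad(m\ge J).
\end{equation}

Choose $\eps>0$ with $\sum_{j<h}|\gamma_j|\eps^{h-j}<|\gamma_h|/2$. For large $B$ and $0<\tau\le\eps$ define
\[
\rho_n=\max(Bn^s,\tau n^S),\qquad W_n=\rho_1\cdots\rho_n,\qquad
K(\tau)=\sup_{n\ge0}\frac{(n+1)^{r+2}|v_n|}{W_n}.
\]
By hypothesis the quotients tend to zero, locally uniformly in $\tau$. So the supremum is attained and $K$ is continuous. Moreover
\[
K(\eps)\le K_0:=\sup_n\frac{(n+1)^{r+2}|v_n|}{\eps^nn!^S}<\infty,
\]
and $K_0$ does not depend on $B$. We claim that if $B$ is large enough, then $K(\tau)\ne2K_0$ for all $\tau$.

Suppose that $K(\tau)=2K_0$, attained at $n$. If $Bn^s\ge\eps n^S$, then $W_n\ge\eps^nn!^S$, which is impossible. Therefore $n\to\infty$ as $B\to\infty$, and $\rho_m\le\eps m^S$ for all $m\ge n$. Since $\rho_m$ is nondecreasing, $W_iW_j\le W_{i+j}$. Also $\sum_{i+j=m}(i+1)^{-2}(j+1)^{-2}=O((m+1)^{-2})$. It follows that
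\[
|[t^m]H[v]|\le CW_m(m+1)^{-2},
\]
with $C$ independent of $B$ and $\tau$.

Now take $m=n+h$ in \eqref{prepared}, divide by $2K_0W_nn^{d_h-r-2}$, and let $B\to\infty$. The term $j=h$ has modulus $|\gamma_h|+o(1)$. By \eqref{polygon}, a term with $j<h$ has modulus at most $|\gamma_j|\eps^{h-j}+o(1)$, and a term with $j>h$ is $O(1/B)$. The right-hand side is $O(B^{-1}n^{r-d_h-s(J-h)})=O(1/B)$. This contradicts the choice of $\eps$ and proves the claim.

By continuity, $K(\tau)<2K_0$ for all $\tau$. Letting $\tau\to0$ gives $|v_n|\le2K_0B^nn!^s$.
\end{proof}

\begin{prop}\label{order}
If $f$ is D-algebraic and divergent, then there is a critical value $s$ such that
\[
B:=\limsup_{n\to\infty}\bigl(|a_n|/n!^s\bigr)^{1/n}
\]
is finite and positive.
\end{prop}

\begin{proof}
Let $s$ be the smallest number, among $0$ and the critical values, for which $|a_n|^{1/n}=O(n^s)$. It exists by (F1) and Lemma~\ref{gap}. Since $f$ diverges, $s>0$. If $B=0$, then Lemma~\ref{gap} contradicts the minimality of $s$.
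\end{proof}

\begin{remark}
That $s$ is critical is Sibuya's theorem~\cite{Sibuya}, and Proposition~\ref{order} should also follow from multisummability. The point for us is that $B>0$.
\end{remark}

With these $s$ and $B$, and $\sigma=\sigma(s)$, we normalize:
\[
b_n=\frac{a_n}{n!^sB^n},\qquad c_j(n)=\frac{\ell_j(n-j)}{n^\sigma B^j}\Bigl(\frac{(n-j)!}{n!}\Bigr)^s .
\]
We put $b_n=0$ for $n<0$. Then $\limsup|b_n|^{1/n}=1$. For a fixed $\eta>0$ and a sequence $x$ of subexponential growth we write
\[
\av{x}_n=\sum_me^{-\eta|n-m|}\,|x_m| .
\]
The next result says that $b_n$ almost satisfies a linear recurrence. The idea that only the extreme terms of a convolution matter is that of Bender~\cite{Bender}.

\begin{prop}\label{recurrence}
Let $f_n^*=\sum_{m\le n/2}a_mt^m$. Then
\begin{equation}\label{exact}
\sum_{0\le j<n/2}\ell_j(n-j)\,a_{n-j}=-[t^n]P[f_n^*].
\end{equation}
Moreover, there is $c>0$ such that, for all $0<\eta<s\log2$ and every $J$,
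\begin{equation}\label{almost}
\sum_{j<J}c_j(n)\,b_{n-j}=O\bigl(n^{r-\sigma-sJ}\av b_n+e^{-cn}\bigr).
\end{equation}
\end{prop}

\begin{proof}
Expand $P[f]$ around $f_n^*$. Terms that are nonlinear in $f-f_n^*$ do not contribute to $t^n$, and the linearizations at $f$ and at $f_n^*$ have the same $\ell_j$ for $j\le n/2$. This gives \eqref{exact}.

The series $\sum x_mt^m$ with $\limsup(|x_m|/m!^s)^{1/m}\le B$ form a ring that is stable under $\tht$ and contains $\C\{t\}$. So the coefficients of $\ell_j$ are $O(j!^sB^je^{\eps j})$ for every $\eps>0$. For $J\le j<n/2$ we have $\binom nj\ge(n/j)^j\ge(n/j)^J2^{j-J}$. Hence
\[
c_j(n)=O\Bigl(n^{r-\sigma}e^{\eps j}\tbinom nj^{-s}\Bigr)=O\bigl(n^{r-\sigma-sJ}e^{-\eta j}\bigr).
\]

The right-hand side of \eqref{exact} is a sum of $n^{O(1)}$ terms $n^{O(1)}p_{m_0}a_{m_1}\cdots a_{m_k}$. Here $k$ is bounded, $p_{m_0}$ is a coefficient of a convergent series, $m_0+\dots+m_k=n$, and $m_1,\dots,m_k\le n/2$. If $m_0>n/3$, such a term is at most $C^nn!^s/m_0!^s$, which is superexponentially smaller than $n!^s$. Otherwise the $m_i$ can be split into two groups, each with sum at least $n/3$. Then $\prod m_i!\le2^{-n/3}n!$, and the term is $O(n!^sB^ne^{\eps n}2^{-sn/3})$. Dividing \eqref{exact} by $n^\sigma n!^sB^n$ yields \eqref{almost}.
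\end{proof}

\section{The asymptotic expansion}\label{sec:main}

We start with an auxiliary fact on oscillations. An \emph{oscillating sum} is a finite sum
\[
E(n)=\sum_\nu\kappa_\nu\,\lambda_\nu^n\,e^{i\Theta_\nu(n)}n^{i\tau_\nu},
\]
where $|\lambda_\nu|=1$, the $\Theta_\nu\in\cQ_p$ and the $\tau_\nu$ are real, and the triples $(\lambda_\nu,\Theta_\nu,\tau_\nu)$ are distinct.

\begin{lemma}\label{osc}
The logarithmic mean $\lim_{N\to\infty}\frac1{\log N}\sum_{n\le N}E(n)/n$ exists and equals the coefficient of the triple $(1,0,0)$. In particular, $|E|^2$ has mean $\sum|\kappa_\nu|^2$, so a nonzero oscillating sum does not tend to zero.
\end{lemma}

\begin{proof}
The derivative of $x\mapsto e^{i\Theta(x)}x^{i\tau-1}$ is $O(x^{-1-1/p})$. If $\lambda\ne1$, summation by parts shows that the partial sums for the triple $(\lambda,\Theta,\tau)$ are bounded. If $\lambda=1$, they differ by $O(1)$ from $\int_0^{\log N}e^{i(\Theta(e^u)+\tau u)}\,du$. Unless $\Theta=0$ and $\tau=0$, the derivative of the phase is eventually monotone and bounded away from zero, so the integral is bounded.
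\end{proof}

\begin{theorem}[Coefficients of divergent D-algebraic series]\label{main}
Let $f=\sum a_nt^n$ be divergent and D-algebraic, and let $s$ and $B$ be as in Proposition~\ref{order}. Then there are an integer $p\ge1$, a real $\phi\in\cQ_p$, and a finite, non-empty family of formal expansions
\[
y_\nu(n)=\lambda_\nu^n\,e^{Q_\nu(n)}\,n^{\beta_\nu}\sum_{m\ge0}q_{\nu,m}(\log n)\,n^{-m/p}
\]
with the following properties.
\begin{enumerate}
\item[(a)] We have $|\lambda_\nu|=1$, $\chi_s\bigl(1/(B\lambda_\nu)\bigr)=0$, $Q_\nu\in\cQ_p$ and $\Re Q_\nu=\phi$. The $q_{\nu,m}$ are polynomials of bounded degree with $q_{\nu,0}\ne0$. The triples $(\lambda_\nu,Q_\nu,\beta_\nu\bmod\frac1p\Z)$ are distinct.
\item[(b)] For every $N$, if the $y_\nu$ are truncated sufficiently far out, then
\[
a_n=n!^sB^n\Bigl(\sum_\nu y_\nu(n)+O\bigl(n^{-N}e^{\phi(n)}\bigr)\Bigr).
\]
\item[(c)] Each $y_\nu$ is a formal solution of the linearized recurrence $\sum_{j\ge0}c_j(n)y(n-j)=0$.
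\item[(d)] There are constants $C$ and $D$ such that $\max_{0\le i<D}|a_{n-i}|\ge n^{-C}n!^sB^ne^{\phi(n)}$ for all large $n$.
\end{enumerate}
\end{theorem}

Collecting the terms with the largest $\Re\beta_\nu=:\beta$, we obtain in particular
\begin{equation}\label{leading}
a_n=n!^sB^ne^{\phi(n)}n^\beta\Bigl(\sum_{k=0}^KE_k(n)(\log n)^k+O(n^{-\eps})\Bigr),
\end{equation}
where $\eps>0$, the $E_k$ are oscillating sums, and $E_K\neq0$.

\begin{proof}
Call a sequence \emph{$N$-small} if it is $O(n^{-N}\av b_n+e^{-cn})$. We shall decrease $\eta$ and $c\le\eta$ finitely many times, always independently of $N$.

\step{Step 1: Reduction to a recurrence of finite order.}
Choose $p$ with $ps\in\Z$. Each nonzero $c_j(n)$ is a power series in $n^{-1/p}$ with leading term $\gamma_jB^{-j}n^{d_j-sj-\sigma}$. Let $z$ act on sequences as the shift $(zx)_n=x_{n-1}$. Formally,
\[
\cL:=\sum_{j\ge0}c_j(n)z^j=\sum_{m\ge0}n^{-m/p}A_m(z),\qquad A_0(z)=\chi_s(z/B),
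\]
and the $A_m$ are polynomials. By \eqref{almost}, the truncation of $\cL$ to $m<pN$ maps $b$ to an $N$-small sequence. Here and below, powers of $n$ are read as $0$ for $n\le0$.

Factor $A_0=UV$, where $U$ is monic of degree $D$ with all zeros on the unit circle, and $V$ has no zero there. Decrease $\eta$ until $V$ has no zero in the annulus $e^{-2\eta}\le|z|\le e^{2\eta}$. Let $\mathcal R$ be the ring of functions holomorphic near this annulus. An element $e(z)=\sum_{i\in\Z}e_iz^i$ of $\mathcal R$ has $e_i=O(e^{-2\eta|i|})$ and acts by $(ex)_n=\sum_ie_ix_{n-i}$. It preserves $N$-smallness, because
\[
\av b_{n-i}\le e^{\eta|i|}\av b_n,\qquad (n-i)^{-N}\le(1+|i|)^Nn^{-N}.
\]
For $\alpha\ge0$, and uniformly in $i\in\Z$,
\[
(n-i)^{-\alpha}=\sum_{k<N}\binom{-\alpha}k(-i)^kn^{-\alpha-k}+O\bigl((1+|i|)^{O(1)}n^{-N}\bigr).
\]
This is Taylor's formula for $|i|\le n/2$ and is trivial otherwise. Thus, when applied to $b$ and modulo $N$-small sequences, truncations of formal series $\sum_mn^{-m/p}e_m(z)$ with $e_m\in\mathcal R$ compose according to the rule
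\[
e(z)\circ n^{-\alpha}=\sum_{k\ge0}\binom{-\alpha}kn^{-\alpha-k}\,(-z\partial_z)^ke(z).
\]

We construct such a series $\mathcal E=\sum_m n^{-m/p}e_m(z)$ with
\[
\mathcal E\cL=U(z)+\sum_{m\ge1}n^{-m/p}U_m(z)=:\mathcal M,
\]
where the $U_m$ are polynomials of degree less than $D$. Take $e_0=1/V$. For $m\ge1$, the coefficient of $n^{-m/p}$ in $\mathcal E\cL$ is $e_mA_0+k_m$, where $k_m\in\mathcal R$ is determined by $e_0,\dots,e_{m-1}$. Let $U_m$ be the Hermite interpolation polynomial of $k_m$ at the zeros of $U$, and put $e_m=(U_m-k_m)/A_0\in\mathcal R$.

It follows that, for every $N$, the truncation of $\mathcal M$ to $m<pN$ maps $b$ to an $N$-small sequence.

\step{Step 2: Diagonalization.}
Assume that $D\ge1$; the case $D=0$ is excluded in Step~3. Put $\bb_n=(b_n,\dots,b_{n-D+1})^{\mathsf T}$. Since $U(0)\ne0$, the operator $\mathcal M$ has a companion matrix $\bA\in GL_D(\C[[n^{-1/p}]])$. The eigenvalues of $\bA(\infty)$ are the reciprocals of the zeros of $U$. Apply (F2). The entries of $\Lambda$ are $\Lambda_\nu(n)=n\log\lambda_\nu+Q_\nu(n)$, with $|\lambda_\nu|=1$ and $U(1/\lambda_\nu)=0$.

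By Borel's lemma we can choose matrix functions $\bA(n)$ and $F(n)$ that have $\bA$ and $\hat F$ as asymptotic expansions. Set $Y(n)=F(n)n^G$. Then $Y(n)$ and $Y(n)^{-1}$ grow at most polynomially. For every $N$, the sequence $\bb_n-\bA(n)\bb_{n-1}$ is $N$-small, and
\[
Y(n)^{-1}\bA(n)Y(n-1)=e^{\Lambda(n)-\Lambda(n-1)}+O(n^{-N}).
\]
Let $\bx_n=Y(n)^{-1}\bb_n$ for large $n$, and $\bx_n=0$ otherwise. We use the maximum norm on vectors. Then $\limsup|\bx_n|^{1/n}=1$. After halving $\eta$ and $c$ to absorb polynomial factors, we get, for every $N$,
\begin{equation}\label{diag}
\bx_n=e^{\Lambda(n)-\Lambda(n-1)}\bx_{n-1}+\mathbf r_n,\qquad
\mathbf r_n=O\bigl(n^{-N}\av{\bx}_n+e^{-cn}\bigr).
\end{equation}

\step{Step 3: Selection of the dominant exponential.}
We use a dichotomy argument in the style of Levinson, cf.~\cite{BL}, adapted to an error term that depends on both the past and the future. Let $\phi_1,\dots,\phi_k$ be the distinct functions $\Re Q_\nu$, in decreasing order of growth. Add $\phi_0(n)=\delta n$ and $\phi_{k+1}(n)=-\delta n$, where $\delta=c/2$. For $i<i'$, the difference $\phi_i-\phi_{i'}$ is eventually increasing and grows like a positive power of $n$. Moreover $\av{e^{\phi_i}}_n=O(e^{\phi_i(n)})$. We claim that, for $0\le i\le k$,
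\begin{equation}\label{descent}
\bx_n=o(e^{\phi_i(n)})\quad\Longrightarrow\quad \bx_n=O(e^{\phi_{i+1}(n)}).
\end{equation}

For $\tau>0$ and large $n_0$, put
\[
W=e^{\phi_{i+1}}+\tau e^{\phi_i},\qquad K_\tau=\sup_{n\ge n_0}|\bx_n|/W(n)<\infty .
\]
By \eqref{diag}, $|\mathbf r_m|\le(CK_\tau+C')m^{-2}W(m)$ for $m>n_0$. Here neither $C$ nor $C'$ depends on $\tau$, and $C$ does not depend on $n_0$. If $\Re Q_\nu$ is one of $\phi_1,\dots,\phi_i$, then $e^{-\Lambda_\nu(n)}x_{\nu,n}\to0$, so
\begin{equation}\label{future}
x_{\nu,n}=-\sum_{m>n}e^{\Lambda_\nu(n)-\Lambda_\nu(m)}r_{\nu,m}.
\end{equation}
For the other components we use
\begin{equation}\label{past}
x_{\nu,n}=e^{\Lambda_\nu(n)-\Lambda_\nu(n_0)}x_{\nu,n_0}+\sum_{n_0<m\le n}e^{\Lambda_\nu(n)-\Lambda_\nu(m)}r_{\nu,m}.
\end{equation}
In both sums, $|e^{\Lambda_\nu(n)-\Lambda_\nu(m)}|W(m)\le W(n)$ by monotonicity. Hence $K_\tau\le CK_\tau/n_0+C''$, with $C''$ independent of $\tau$. Taking $n_0>2C$ and letting $\tau\to0$ proves \eqref{descent}.

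If $D=0$, then $b$ itself is $2$-small by Step~1. The same supremum argument with $W(n)=e^{-\delta n}+\tau e^{\delta n}$ gives $b_n=O(e^{-\delta n})$, which is false. So $D\geq1$.

We know that $\bx_n=o(e^{\phi_0(n)})$ and $\bx_n\ne O(e^{\phi_{k+1}(n)})$. By \eqref{descent} there is $\phi\in\{\phi_1,\dots,\phi_k\}$ such that $\bx_n$ is $O(e^{\phi(n)})$ but not $o(e^{\phi(n)})$.

\step{Step 4: The expansion.}
Now \eqref{diag} gives $\mathbf r_n=O(n^{-N}e^{\phi(n)})$ for every $N$. If $\Re Q_\nu$ grows faster than $\phi$, then \eqref{future} gives $x_{\nu,n}=O(n^{1-N}e^{\phi(n)})$. If it grows more slowly, then \eqref{past} gives the same bound, because $m^{-N}e^{\phi(m)-\Re Q_\nu(m)}$ eventually increases to infinity. If $\Re Q_\nu=\phi$, then $e^{-\Lambda_\nu(n)}x_{\nu,n}=\kappa_\nu+O(n^{1-N})$ for some constant $\kappa_\nu$. Put $\kappa_\nu=0$ in the first two cases. The vector $\kappa$ is nonzero by the choice of $\phi$, and
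\[
\bb_n=F(n)\,n^Ge^{\Lambda(n)}\kappa+O\bigl(n^{-N}e^{\phi(n)}\bigr)\qquad\text{for every }N.
\]
Since $|\bx_n|\asymp e^{\phi(n)}$, we get (d). The first component gives (a) and (b), and the family is non-empty by (d).

Finally, insert the expansion into \eqref{almost} with large $J$. We find that the formal expansion $\sum_\nu\cL y_\nu$ is asymptotically $O(n^{-N}e^{\phi(n)})$ for every $N$. By Lemma~\ref{osc}, applied to its leading terms as in \eqref{leading}, it vanishes identically. Since the triples in (a) are distinct, each $\cL y_\nu$ vanishes. This is (c).
\end{proof}

\section{A universal law for specifications with pointing}\label{sec:schema}

Pointing at $i$ distinct atoms corresponds to the operator $t^i\frac{d^i}{dt^i}$. So a recursive specification built from sums, products and pointing leads to an equation
\begin{equation}\label{spec}
f=a_0+t\,\Psi\bigl(t,f,tf',\dots,t^rf^{(r)}\bigr),
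\end{equation}
where $a_0\ge0$ and $\Psi\in\C\{t\}[y_0,\dots,y_r]$ has nonnegative coefficients. There is a unique solution, and its coefficients are nonnegative. The linearization is $L=1-\sum_{j\ge1}t^j\psi_j(\tht)$, where each $\psi_j$ is a nonnegative combination of falling factorials. Thus $\psi_j$ has degree $d_j$ and leading coefficient $|\gamma_j|$.

\begin{theorem}[Universal law]\label{schema}
Assume that $r\ge1$, that $\Psi$ involves $y_r$, and that $f$ is not a polynomial. Let $s=\max_{j\ge1}d_j/j$, let $I$ be the set of indices attaining this maximum, and let $D=\gcd I$. Define $B>0$ by $\sum_{j\in I}|\gamma_j|B^{-j}=1$. Then
\[
a_n=\bigl(C_n+O(n^{-\eps})\bigr)\,n!^sB^ne^{Q(n)}n^\beta ,
\]
where $\eps>0$, the sequence $C_n\ge0$ has period $D$ and is not identically zero, and $Q\in\cQ_p$ and $\beta$ are real and determined by finitely many of the $\psi_j$. In particular, if $D=1$, then $a_n\sim C\,n!^sB^ne^{Q(n)}n^\beta$ with $C>0$.
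\end{theorem}

\begin{proof}
By positivity, $\partial_{y_r}\Psi$ does not vanish at $f$. So Section~\ref{sec:lin} applies, $s>0$ is the largest critical value, and $\chi_s(z)=1-\sum_{j\in I}|\gamma_j|z^j$.

\step{Step 1: The growth rate.}
Identity \eqref{exact} holds for any series solving the equation. It gives $a_n\ge\sum_{j\in I}\psi_j(n-j)a_{n-j}$ for large $n$. Since $f$ is not a polynomial, $a_n>0$ for all large $n$ in some residue class modulo $D$. For $0<B'<B$ we have $\sum_{j\in I}|\gamma_j|B'^{-j}>1$, so induction gives $a_n\ge c\,n!^sB'^n$ for large $n$ in this class, with some $c>0$.

Thus $f$ diverges, Proposition~\ref{order} holds with this $s$, and the constant in it is at least $B$. It equals $B$ by Theorem~\ref{main}(a), because $\chi_s$ has no zero of modulus less than $1/B$. The zeros of modulus $1/B$ are the numbers $1/(B\lambda)$ with $\lambda^D=1$.

\step{Step 2: The formal solutions.}
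We have $c_0=1$. For $\psi_j\ne0$,
\[
u_j(n):=-c_j(n)=|\gamma_j|B^{-j}n^{-e_j}\bigl(1+O(1/n)\bigr),\qquad e_j=sj-d_j\ge0 .
\]
Let $\lambda^D=1$. For a formal solution $y$ without logarithms that belongs to $\lambda$, write $y(n-1)/y(n)=\lambda^{-1}\xi(n)$. Then $\xi=1+O(n^{-1/p})$ and
\begin{equation}\label{riccati}
\sum_{j\ge1}\lambda^{-j}u_j(n)\,\xi(n)\xi(n-1)\cdots\xi(n-j+1)=1 .
\end{equation}
At each order in $n^{-1/p}$, the new coefficient of $\xi$ enters with the factor $\mu=\sum_{j\in I}j|\gamma_j|B^{-j}>0$. So \eqref{riccati} has a unique solution $\xi_\lambda$. It yields a formal solution $y_\lambda=\lambda^ne^{Q_\lambda(n)}n^{\beta_\lambda}(1+\cdots)$, unique up to a factor. The data $Q_\lambda$ and $\beta_\lambda$ depend only on the finitely many $\psi_j$ with $e_j\le1$, and they are real for $\lambda=1$.

Logarithms cannot occur. Otherwise, up to a factor, a solution would be $y_\lambda\cdot(\log^kn+v\log^{k-1}n+\cdots)$ with $k\ge1$ and $v\in\C((n^{-1/p}))$. Put $w=k\log n+v$. The coefficient of $\log^{k-1}n$ in the recurrence gives
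\[
\sum_ju_j(n)\frac{y_\lambda(n-j)}{y_\lambda(n)}\bigl(w(n-j)-w(n)\bigr)=0 .
\]
But the left-hand side is $-\mu w'(n)(1+\cdots)$, and $w'$ contains the term $k/n$.

\step{Step 3: Positivity.}
By Theorem~\ref{main}, the expansion of $b_n$ is $\sum_\lambda\kappa_\lambda y_\lambda$, and \eqref{leading} holds with $K=0$. Since $a_n\ge0$, we have $E_0=|E_0|+o(1)$. As $E_0$ is bounded and $|E_0|^2$ has positive mean, $E_0$ has positive mean. By Lemma~\ref{osc}, this forces $\kappa_1\ne0$.

For $\lambda\ne1$, let $e>0$ be the least $e_j$ with $\psi_j\ne0$ and $\lambda^j\ne1$. If there is no such $j$, then $y_\lambda=\lambda^ny_1$. Otherwise, comparing \eqref{riccati} for $\lambda$ and for $1$ gives
\[
\xi_\lambda-\xi_1=\frac{n^{-e}}\mu\sum_{j:\ e_j=e}|\gamma_j|B^{-j}\bigl(1-\lambda^{-j}\bigr)+\cdots ,
\]
and the sum has positive real part. If $e\le1$, then $y_\lambda/y_1=O(n^{-\eps})$. If $e>1$, then $y_\lambda/y_1=\lambda^n+O(n^{-\eps})$. The assertion follows with $Q=Q_1$ and $\beta=\beta_1$.
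\end{proof}

\begin{remark}
As an illustration, closed linear lambda-terms satisfy $f=t^2+tf^2+2t^4f'$. Here $\psi_3(x)=2x+2$, so $s=1/3$, $B=2^{1/3}$ and $D=3$. Equation \eqref{riccati} gives $Q=0$ and $\beta=-1/3$. We recover the known order $n^{-1/6}(2n/e)^{n/3}$, see~\cite{BGGJ}.
\end{remark}

\section{Histories and trees}\label{sec:hist}

Read backwards, Theorem~\ref{main} turns asymptotic information into transcendence.

\begin{corollary}\label{tests}
A divergent series $\sum a_nt^n$ is not D-algebraic in either of the following cases.
\begin{enumerate}
\item[(i)] For every $s>0$, the number $\limsup|a_n|^{1/n}n^{-s}$ is $0$ or $\infty$.
\item[(ii)] We have $a_n=n!^s\omega^nn^\beta(C+\delta_n)$, where $s>0$, $\beta$ is real, $C\omega\ne0$ and $\delta_n\to0$, but $\delta_n\ne O(n^{-\eps})$ for every $\eps>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (i) contradicts Proposition~\ref{order}. In case (ii), formula \eqref{leading} would give
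\[
C+\delta_n=e^{\phi(n)}n^{\beta'}\Bigl(\sum_{k\le K}E_k(n)\log^kn+O(n^{-\eps})\Bigr)
\]
with oscillating sums $E_k$ and $E_K\ne0$. As $E_K$ is bounded and does not tend to zero, we must have $\phi=0$, $\beta'=0$ and $K=0$. Then $E_0-C\to0$. Hence $E_0=C$ by Lemma~\ref{osc}, and $\delta_n=O(n^{-\eps})$.
\end{proof}

In a history, each step creates either a vertex, with weight $\alpha>0$, or an edge, in one of $w(k)$ ways when $k$ vertices are present. The generating function is
\[
T(t)=\sum_{m\ge0}\ \prod_{k=1}^m\frac{\alpha t}{1-w(k)t}.
\]
The two models of~\cite{ABDG} are $w(k)=\binom k2$ and $w(k)=k^2$, and hypergraphs correspond to higher degrees.

\begin{theorem}\label{histories}
Let $w$ be a polynomial of degree $d\ge1$ that is nonnegative on the positive integers. Then $T$ is not D-algebraic. The same holds for every series whose coefficients differ from those of $T$ by a factor $e^{O(n)}$.
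\end{theorem}

\begin{proof}
Creating $m=\lfloor n/\log n\rfloor$ vertices first gives
\[
[t^n]T\ge\alpha^mw(m)^{n-m}\ge e^{-O(n)}(n/\log n)^{dn}.
\]
Conversely, $[t^n]T\le e^{O(n)}\max_mm^{d(n-m)}$. If $m=xn/\log n$ with $x\ge1$ and $n$ is large, then $m^{-m}\le e^{-xn/2}\le x^{-n}$. So $m^{n-m}\le(n/\log n)^n$ for all $m\geq1$. Hence $([t^n]T)^{1/n}\asymp(n/\log n)^d$, and Corollary~\ref{tests}(i) applies.
\end{proof}

\begin{remark}
For the directed model of~\cite{ABDG} with $\alpha=1$, this is Klazar's theorem. The second assertion covers constrained models, for which no functional equation is available. For example, there are at least $(m^2/4)^{n-2m}$ histories of simple connected graphs, with $m$ as above: create $m$ vertices, then a spanning path, then distinct edges. Likewise, the number of closed lambda-terms of size $n$ is $(n/\log n)^{n/2}e^{O(n)}$ by~\cite[Thm.~3]{BGGJ}. So neither generating function is D-algebraic.
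\end{remark}

The test can be iterated, since the correction terms of an expansion again form a D-algebraic series. The following statement is in the spirit of Borinsky's asymptotic derivation~\cite{Borinsky}.

\begin{prop}\label{closure}
Let $f$ be D-algebraic, and suppose that $a_n$ has the asymptotic expansion $\sum_{m\ge0}g_m\,\omega^{m-n}\Gamma(n-m+\beta)$ with $g_0\ne0$. Then $\sum g_mt^m$ is D-algebraic.
\end{prop}

\begin{proof}
Consider the linear map
\[
e^{-\omega/t}t^{m-\beta}\longmapsto\omega^{m-n}\Gamma(n-m+\beta)\qquad(m\in\Z).
\]
It turns multiplication by $t$ into the shift $n\mapsto n-1$, and $\tht$ into multiplication by $n$. Put $y=e^{-\omega/t}t^{-\beta}\sum g_mt^m$. Then the image of $\sum_{j<J}t^j\ell_j(\tht)y$ is the asymptotic expansion of $\sum_{j<J}\ell_j(n-j)a_{n-j}$. By \eqref{almost} with $s=1$, this sum is $O(n!\,|\omega|^{-n}n^{C-J})$, with $C$ independent of $J$. Hence $Ly=0$. This is a nonzero linear differential equation for $\sum g_mt^m$ with D-algebraic coefficients.
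\end{proof}

\begin{theorem}\label{cayley}
The series $\sum_{n\ge1}n^{n-1}t^n$ is not D-algebraic.
\end{theorem}

\begin{proof}
The exponential generating function $Y_0(x)$ solves $Ye^{-Y}=x$. Let $Y_1(x)>1$ be the other real solution for $0<x<1/e$, and put $v=1-ex$. The singular part of $Y_0$ at $x=1/e$ is $\sqrt v\,h(v)$, where
\[
h(v)=\frac{Y_0-Y_1}{2\sqrt v}=\sum_{m\ge0}h_mv^m,\qquad h_0=-\sqrt2 .
\]
By singularity analysis~\cite[Ch.~VI]{FS}, $n^{n-1}$ has an expansion as in Proposition~\ref{closure}, with $\omega=1/e$, $\beta=-1/2$ and
\[
g_m=\frac{e^mh_m}{\Gamma(-m-\frac12)}=-\frac{(-e)^m}\pi\,\Gamma\bigl(m+\tfrac32\bigr)h_m .
\]
The only finite critical or asymptotic values of $Ye^{-Y}$ are $1/e$ and $0$, and a loop around $1/e$ exchanges $Y_0$ and $Y_1$. So $h$ is holomorphic in $\C\setminus[1,\infty)$. As $v\to1$ in this domain, $Y_0$ stays analytic, $Y_1\sim\log\frac1{1-v}$, and $\frac{dY_1}{dv}=\frac1{1-v}\bigl(1+\frac1{Y_1-1}\bigr)$. Therefore
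\[
h'(v)=-\frac1{2(1-v)}\Bigl(1+\frac{1+o(1)}{\log\frac1{1-v}}\Bigr).
\]
The transfer theorems~\cite[Thms.~VI.2 and VI.3]{FS} now yield
\[
g_m=\frac{(-e)^m\,m!}{2\pi\sqrt m}\Bigl(1+\frac{1+o(1)}{\log m}\Bigr).
\]
By Corollary~\ref{tests}(ii), the series $\sum g_mt^m$ is not D-algebraic. Proposition~\ref{closure} completes the proof.
\end{proof}

\section{Meromorphic Borel transforms and the Pak--Yeliussizov conjecture}\label{sec:mero}

For $F=\sum F_nt^n$ let $\cB F=\sum F_nx^n/n!$. Theorem~\ref{main} sees only the singularities of $\cB f$ that are closest to the origin. In the meromorphic case we can control all of them. The underlying principle, that Borel singularities solve the linearized equation, is that of \'Ecalle's bridge equation~\cite{Ecalle}. We give a direct proof, which needs no growth assumption.

\begin{theorem}\label{mero}
Let $f$ be D-algebraic, and suppose that $g=\cB f$ converges near $0$ and extends meromorphically to $\C$. Then every pole of $g$ is a zero of $\chi_1$, so that $g$ has at most $r$ distinct poles. Moreover, $g$ is the sum of a rational function and an entire function of finite order.
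\end{theorem}

\begin{proof}
Consider a pole of $g$. After a rotation of $t$ it is positive. Choose a larger number $R$ that is not a pole. Then choose $\theta>0$ so small that our pole is less than $R'=R\cos\theta$ and all poles in the sector $|x|\le R$, $|\arg x|\le\theta$ are real. For functions of $t>0$, we write $u\equiv v$ if $u-v=O(t^{-C}e^{-R'/t})$ for some $C$, as $t\to0$.

\step{Step 1: Truncated Laplace transforms.}
Let $\mathcal A$ be the set of series $F$ such that $\cB F$ converges and continues analytically along both segments $[0,Re^{\pm i\theta}]$. We have
\[
\cB(\tht F)=x\,(\cB F)',\qquad \cB(FG)=\frac d{dx}\int_0^x\cB F(\xi)\,\cB G(x-\xi)\,d\xi .
\]
So $\mathcal A$ is a ring that is stable under $\tht$ and contains $f$ and $\C\{t\}$. Define
\[
F^\pm(t)=\frac1t\int_0^{Re^{\pm i\theta}}e^{-x/t}\,\cB F(x)\,dx .
\]
By Watson's lemma, $F^\pm$ has the asymptotic expansion $F$. Fubini's theorem and an integration by parts give $(FG)^\pm\equiv F^\pm G^\pm$. If $F$ converges, then $F^\pm\equiv F$.

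Let $\mathbf f^\pm=((\tht^if)^\pm)_{0\le i\le r}$. Let $\mathcal D=\C\{t\}[t^{-1}][y_0,\dots,y_r]$, and let $\mathcal I$ be the ideal of all $H\in\mathcal D$ with $H[f]=0$. We have shown that $H(\mathbf f^\pm)\equiv0$ if $H\in\mathcal I$. If $H\notin\mathcal I$, then $H(\mathbf f^\pm)$ is asymptotic to a nonzero multiple of a power of $t$.

By the residue theorem, $\mathbf f^-\equiv\mathbf f^++\boldsymbol\Delta$. Here $\boldsymbol\Delta=(\tht^i\Delta)_{0\le i\le r}$ and
\[
\Delta=\frac{2\pi i}t\sum_{\omega}\operatorname*{Res}_{x=\omega}e^{-x/t}g(x)=\sum_\omega e^{-\omega/t}p_\omega(1/t).
\]
The sum runs over the poles in $(0,R)$, and the $p_\omega$ are nonzero polynomials.

\step{Step 2: Iterating the jump.}
Let $\mathcal J$ be the vector space of finite sums $\sum_{a\ge0}e^{-a/t}H_a(\mathbf y)$ with $H_a\in\mathcal D$, such that $H_a\in\mathcal I$ for all $a<R'$. Take $H\in\mathcal I$ and expand
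\[
H(\mathbf y+\boldsymbol\Delta)=\sum_ae^{-a/t}H_a(\mathbf y).
\]
At $\mathbf y=\mathbf f^+$ the left-hand side is $\equiv H(\mathbf f^-)\equiv0$. Suppose that $a<R'$ is minimal with $H_a\notin\mathcal I$. Then the right-hand side is asymptotic to a nonzero multiple of $t^ke^{-a/t}$ for some $k$, a contradiction. So $H(\mathbf y+\boldsymbol\Delta)\in\mathcal J$.

It follows that the substitution $\mathbf y\mapsto\mathbf y+\boldsymbol\Delta$ maps $\mathcal J$ into itself. Hence $P(\mathbf y+k\boldsymbol\Delta)\in\mathcal J$ for every integer $k\ge0$. This expression is a polynomial in $k$, so its linear coefficient $\sum_i\partial_{y_i}P(\mathbf y)\,\tht^i\Delta$ lies in $\mathcal J$. In other words,
\[
L\bigl(e^{-\omega/t}p_\omega(1/t)\bigr)=0\qquad\text{for every pole }\omega\in(0,R').
\]
To leading order, $t^j\ell_j(\tht)$ multiplies $e^{-\omega/t}p_\omega(1/t)$ by $\gamma_j\omega^{d_j}t^{j-d_j}$. The lowest power of $t$ therefore gives $\chi_1(\omega)=0$. The exponents $j=d_j-\sigma(1)$ occurring in $\chi_1$ lie in an interval of length $r$, so $\chi_1$ has at most $r$ nonzero zeros.

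\step{Step 3: The entire part.}
Subtracting the principal parts from $g$ changes $f$ by a D-finite series. So we may assume that $g$ is entire, which means $|a_n|^{1/n}=o(n)$. By Proposition~\ref{order}, $|a_n|^{1/n}=O(n^s)$ for some $s<1$. Hence $g$ has order at most $1/(1-s)$.
\end{proof}

\begin{corollary}\label{PY}
Let $f$ and $g$ be the ordinary and the exponential generating function of a sequence. Then $f$ is either D-finite or not D-algebraic, and so the Pak--Yeliussizov conjecture holds, in each of the following cases.
\begin{enumerate}
\item[(a)] $g$ is meromorphic in $\C$ with infinitely many poles, or entire of infinite order.
\item[(b)] $1/g$ is entire.
\item[(c)] $g$ is a rational function of $x$ and of finitely many exponentials $e^{\lambda x}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $f$ is D-algebraic. Theorem~\ref{mero} excludes (a). In the other cases it provides a nonzero polynomial $q$ such that $qg$ is entire of finite order. In case (b), Hadamard's theorem shows that $g$ is a rational function times the exponential of a polynomial. In case (c), an entire quotient of two exponential polynomials is an exponential polynomial divided by a polynomial~\cite{BD}. In both cases $g$ is D-finite, and hence so is $f$.
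\end{proof}

\begin{remark}
Case (a) contains the Bell, Bernoulli, Euler and Genocchi numbers known from~\cite{Klazar,BDR}. It also contains the derivatives of any nonconstant elliptic function at a regular point, and the numbers of set partitions with block sizes in an arbitrary infinite set. Case (b) covers all labelled sets and sequences of components whose exponential generating function is entire.
\end{remark}

\section{Conclusion}

Nonlinear differential equations produce no new asymptotic scales for divergent series. This gives a general transfer theorem for specifications with pointing. It also explains why the histories of~\cite{ABDG} lie outside this framework: their Lambert-type growth falls into a gap that no algebraic differential equation can reach.

Several questions remain. We show that the constants in Theorem~\ref{main} are not all zero, but we do not compute them, and we do not describe the exponentially smaller terms. It would also be natural to look for a classification that allows substitutions such as $t\mapsto t/(1-t)$, where the Lambert $W$-function does appear.

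The Pak--Yeliussizov conjecture remains open in general. In particular, our methods say nothing about convergent ordinary generating functions, and the following observation shows that this case is delicate. For $a_n=\frac1{n!}\sum_{m\in\Z}m^{2n}e^{-m^2}$ we have
\[
\sum_{n\ge0}a_nt^n=\sum_{m\in\Z}e^{-m^2(1-t)},\qquad
\sum_{n\ge0}\frac{a_nx^n}{(2n-1)!!}=\sum_{m\in\Z}e^{-m^2}\cosh\bigl(m\sqrt{2x}\bigr).
\]
Both are theta functions, and so they satisfy algebraic differential equations with polynomial coefficients. The first has a natural boundary and is not D-finite. Thus, at least for real sequences, the conjecture becomes false when $n!$ is replaced by $(2n-1)!!$.

\end{document}
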